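\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newenvironment{define}{\par\medskip\noindent{\bf Definition:}}{\par\medskip}
\newenvironment{note}{\par\medskip\noindent{\em Note:}}{\par\medskip}
\newenvironment{ex}{\par\medskip\noindent{\bf Example:}}{\par\medskip}
\newenvironment{pf}[1][Proof]{\par\noindent{\bf #1:}}{\ \rule{2mm}{3mm}\par\medskip}

\newcommand{\PP}{{\bf P}}
\newcommand{\ZZ}{{\bf Z}}
\newcommand{\OO}{{\cal O}}
\newcommand{\one}{{\bf 1}}
\newcommand{\ee}{{\bf e}}
\newcommand{\pr}{{\rm pr}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{Supernatural bundles, natural cohomology, and Boij--S\"oderberg cones of projective varieties}
\author{Claude}
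\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a smooth, or more generally locally Cohen--Macaulay, projective variety of dimension $n$ with a fixed embedding. We study the cone spanned by the cohomology tables of the vector bundles on $X$. It lies in the corresponding cone for $\PP^n$, whose extremal rays are indexed by the sequences of integers $z_1>\cdots>z_n$. Eisenbud and Schreyer conjectured that the two cones are equal, but this is now known to fail.

We show that it can fail only along rays in which two of the $z_i$ are close together. There is a constant $s$ such that every sequence whose gaps are all at least $s$ is the root sequence of a supernatural vector bundle on $X$. No congruence condition is imposed on the gaps, and their ratios are arbitrary.

It follows that every rational polynomial of degree $n$ whose roots are real and at least $s+1$ apart is, up to a constant factor, the Hilbert polynomial of a vector bundle with natural cohomology on $X$. The main tool is an inequality for the growth of subspaces of intermediate cohomology under multiplication on a product of projective lines.
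\end{abstract}

Notation: The ground field $k$ is algebraically closed, of any characteristic. We write $X\subset\PP^N$ for a reduced and irreducible projective variety of dimension $n\geq1$ and degree $e$ whose local rings are Cohen--Macaulay. Nothing is assumed about its homogeneous coordinate ring. We fix a general linear projection $\pi:X\to\PP^n$; it is finite, flat and generically \'etale. The standard basis of $\ZZ^r$ is $\ee_1,\ldots,\ee_r$, its sum is $\one$, and inequalities between vectors are meant coordinatewise.

We shall use the following terms.

\begin{define}
The {\bf cohomology table} of a vector bundle $E$ on $X$ is the array of numbers $h^i(X,E(t))$. Let $C(X)$ be the set of non-negative rational combinations of such tables. A bundle $E\neq0$ has {\bf natural cohomology} if for each $t$ at most one $H^i(X,E(t))$ is nonzero. It is {\bf supernatural}, with {\bf root sequence} the integers $z_1>\cdots>z_n$, if
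$$H^i(X,E(t))\neq0\iff z_i>t>z_{i+1},$$
where $z_0=\infty$ and $z_{n+1}=-\infty$. The sequence is {\bf $s$-separated} if $z_i-z_{i+1}\geq s$ for $1\leq i<n$.
\end{define}

The Hilbert polynomial of a supernatural bundle is a multiple of $\prod(t-z_i)$, so the root sequence determines the table up to a scalar.

\section{Introduction and earlier results}

One would like to know which arrays of numbers occur as the cohomology of a vector bundle on a given variety. An old special case, studied on $\PP^3$ by Hartshorne and Hirschowitz [HaHi82], is to decide which Hilbert polynomials belong to bundles with natural cohomology. For projective space, and up to multiples, the tables were described by Eisenbud and Schreyer in their proof of the Boij--S\"oderberg conjectures:

\begin{thm}\label{ES}
{\rm([EiSc09])}: Every sequence $z_1>\cdots>z_n$ is the root sequence of a supernatural bundle on $\PP^n$. The cohomology table of any vector bundle on $\PP^n$ is a finite positive rational combination of tables of supernatural bundles.
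\end{thm}

Since $\pi_*$ takes vector bundles to vector bundles, $C(X)\subset C(\PP^n)$. Eisenbud and Schreyer [EiSc11] conjectured that the cone of cohomology tables of a variety depends only on its dimension. They showed that this is equivalent to the existence of an Ulrich sheaf [EiSc03], that is, of a supernatural sheaf with roots $-1,\ldots,-n$. In positive characteristic, Iyengar, Ma and Walker [IyMaWa23] proved that the cones of tables of coherent sheaves have the same closure. Over the complex numbers the conjecture is false. There are surfaces on which $\sum_t h^1(E(t))$ is bounded below by a positive multiple of $\rank E$ (see Anghel and Chindea [AnCh26]), and on these no supernatural bundle has two consecutive roots.

This leaves the question of which extremal rays of $C(\PP^n)$ do lie in $C(X)$. For curves all of them do. For smooth surfaces, Coskun and Huizenga [CoHu20] constructed Ulrich bundles for large multiples $\OO_X(d)$ of the polarization, and these are supernatural for $\OO_X(1)$ with gap $d$. In higher dimension there are several gaps. An Ulrich bundle for $\OO_X(d)$, tensored with bundles from projective space as in [EiSc11], only produces sequences in which every gap is divisible by $d$. Our main result allows the gaps to be prescribed independently.

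\begin{thm}\label{main}
There is an integer $s\geq1$, depending only on $X\subset\PP^N$, such that every $s$-separated sequence $z_1>\cdots>z_n$ is the root sequence of a supernatural vector bundle on $X$.
\end{thm}

Thus the conjecture of Eisenbud and Schreyer holds on every face of the cone on which the roots are kept apart:

\begin{cor}\label{cone}
Let $u_i\leq v_i$, for $1\leq i\leq n$, be integers with $u_i-v_{i+1}\geq s$ for $i<n$, and put $v_0=\infty$, $u_{n+1}=-\infty$. Suppose that the array $(\gamma_{i,t})$ vanishes unless $u_{i+1}<t<v_i$. Then $\gamma\in C(X)$ if and only if $\gamma\in C(\PP^n)$.
\end{cor}

The freedom to move one root by one step, while the others stay fixed, also gives an existence theorem for natural cohomology.

\begin{cor}\label{natural}
Let $P\in{\bf Q}[t]$ be monic of degree $n$, with real roots $\xi_1>\cdots>\xi_n$ such that $\xi_i-\xi_{i+1}\geq s+1$. Then some positive multiple of $P$ is the Hilbert polynomial of a vector bundle on $X$ with natural cohomology.
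\end{cor}

Following [EiSc09], we obtain our bundles as direct images from a finite cover built from $(\PP^1)^n$. On that cover they are kernels of general maps $A^p\to\bigoplus B_l^{q_l}$, and we must show that such a map is bijective on cohomology at each of the $n$ roots. This is a semistability question for a Kronecker module. The use of such modules to produce sheaves without cohomology goes back to the treatment of Faltings' theorem [Fa93] by \'Alvarez-C\'onsul and King [AlKi07]. Here the modules are made of intermediate cohomology, and the estimate has to be uniform when the gaps are of very different sizes. We prove such an estimate in section \ref{spread}. In section \ref{cover} we construct the cover and the bundle $A$, and in section \ref{kernels} we prove Theorem \ref{main}. The corollaries are deduced in section \ref{comments}.

We do not compute $s$ or the ranks of the bundles, and our method says nothing about gaps smaller than $s$. So the following problem remains:

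\smallskip
{\sl Find the least $s$ for which Theorem \ref{main} holds, in terms of the geometry of $X$.}
\smallskip

\section{Growth of subspaces of cohomology}\label{spread}

\begin{define}
Let $E$ and $F$ be nonzero finite-dimensional vector spaces. The {\bf density} of a subspace $U\subset E$ is $\theta(U)=\dim U/\dim E$. If $W$ is a linear space of maps $E\to F$, we write $WU$ for the span of the vectors $w(u)$. We say that $W$ {\bf spreads} if $\theta(WU)\geq\theta(U)$ for every $U\subset E$.
\end{define}

\begin{lem}\label{formal}
\begin{enumerate}
\item[(a)] If $W\subset\Hom(E,F)$ and $W'\subset\Hom(F,G)$ spread, then so does any space containing their composites.
\item[(b)] If $W$ spreads, then so does its transpose $W^t\subset\Hom(F^*,E^*)$.
\item[(c)] Let $0\to F'\to F\to F''\to0$ be exact and let $W\subset\Hom(E,F)$. If $W\cap\Hom(E,F')$ and the image of $W$ in $\Hom(E,F'')$ spread, then so does $W$.
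\end{enumerate}
\end{lem}

\begin{pf}
Part (a) is clear. For (b), let $V\subset F^*$ and put $U=(W^tV)^\perp$. Then $WU\subset V^\perp$, so $1-\theta(W^tV)=\theta(U)\leq1-\theta(V)$. In (c) we have $\dim WU\geq\theta(U)\dim F'+\theta(U)\dim F''$.
\end{pf}

We need the following known analogue of Hall's marriage theorem. Its hypothesis is King's criterion for semistability [Ki94], and the semi-invariants of the Kronecker quiver are spanned by determinants of block matrices [DeWe00]. See also [FoRe04].

\begin{thm}\label{king}
{\rm([Ki94], [DeWe00])}: Let $V$, $V'$ be vector spaces of the same finite dimension, and let ${\cal W}\subset\Hom(V,V')$ be a subspace with $\dim{\cal W}U\geq\dim U$ for all $U\subset V$. Then for some $m\geq1$ there is an invertible map $V^m\to V'^m$ all of whose blocks lie in ${\cal W}$.
\end{thm}

\begin{lem}\label{hall}
Suppose that $W_l\subset\Hom(E,F_l)$ spreads for $l=1,\ldots,n$, and that $p,q_1,\ldots,q_n$ are positive integers with $p\dim E=\sum q_l\dim F_l$. Then for all sufficiently divisible $m$ there is an invertible map $E^{mp}\to\bigoplus F_l^{mq_l}$ with blocks in the $W_l$.
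\end{lem}

\begin{pf}
Let ${\cal W}$ be the space of all maps $E^p\to\bigoplus F_l^{q_l}$ with blocks in the $W_l$. Given $U\subset E^p$, let $U_0\subset E$ be the sum of its $p$ projections. Then ${\cal W}U=\bigoplus(W_lU_0)^{q_l}$ has dimension at least
$$\theta(U_0)\sum q_l\dim F_l=p\dim U_0\geq\dim U.$$
Apply Theorem \ref{king}, and take direct sums to pass to multiples of $m$.
\end{pf}

For the rest of this section we work on $(\PP^1)^r$ with $r\geq1$, and all bundles are nonzero. Its $\ZZ^r$-graded coordinate ring is $S=k[x_1,y_1,\ldots,x_r,y_r]$. For $a\in\ZZ^r$ put $\langle a\rangle=\min_j|a_j|$, and let $\nu(a)$ be the number of negative coordinates of $a$.

\begin{lem}\label{pure}
Let $F$ be a vector bundle on $(\PP^1)^r$. If $\langle a\rangle$ is large, then $H^i(F(a))=0$ for $i\neq\nu(a)$. Writing $H(F(a))$ for the remaining group, we have
$$\dim H(F(a))/\dim H(\OO(a))\longrightarrow\rank F\qquad\mbox{as }\langle a\rangle\to\infty.$$
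\end{lem}

\begin{pf}
For line bundles this is the K\"unneth formula. By the syzygy theorem, $F$ has a finite left resolution by sums of line bundles, which gives the vanishing for $i>\nu(a)$. The dual of such a resolution of $F^*$ gives it for $i<\nu(a)$. The limit follows by taking Euler characteristics.
\end{pf}

\begin{define}
For vector bundles $E$, $F$ on $(\PP^1)^r$ we write $E\preceq F$ if, for all $a$ with $\langle a\rangle$ sufficiently large, the space of maps $H(E(a))\to H(F(a))$ induced by $\Hom(E,F)$ spreads.
\end{define}

This relation is unchanged when $E$ and $F$ are twisted by the same line bundle. By Lemma \ref{formal} it is transitive, and by Serre duality $E\preceq F$ implies $F^*\preceq E^*$. Our aim is to show that $\OO\preceq F(b)$ for large $b$. We first bound the failure of flatness of a module representing $F$. We write $H_*(x_j,y_j;Q)$ for the total Koszul homology of a module $Q$.

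\begin{lem}\label{tor}
Let $\Gamma$ be a finitely generated graded $S$-module whose sheaf is locally free. There are constants $c_0$ and $C_0$ such that, for every graded $S$-module $Q$ with finite-dimensional pieces and every $b\in\ZZ^r$,
$$\sum_{i>0}\dim\Tor_i^S(\Gamma,Q)_b\leq C_0\max_{j,v}\dim H_*(x_j,y_j;Q)_v,$$
where $1\leq j\leq r$ and $b-c_0\one\leq v\leq b+c_0\one$.
\end{lem}

\begin{pf}
If $P$ is a finite free resolution of $\Gamma$, then $P\otimes Q=\Hom(P^*,Q)$. This gives a spectral sequence
$$\Ext^p_S(\Ext^q_S(\Gamma,S),Q)\Longrightarrow\Tor^S_{q-p}(\Gamma,Q).$$
Only terms with $q>0$ contribute to $\Tor_i$ for $i>0$. For $q>0$ the sheaf of $\Ext^q_S(\Gamma,S)$ is zero, so this module is killed by a power of $\bigcap_j(x_j,y_j)$ [Co95]. A prime filtration of it therefore has finitely many quotients, each a finitely generated graded module $G$ over one of the polynomial rings $S^{(j)}=S/(x_j,y_j)$. For such a $G$ we have the change of rings spectral sequence
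$$\Ext^p_{S^{(j)}}(G,\Ext^q_S(S^{(j)},Q))\Longrightarrow\Ext^{p+q}_S(G,Q).$$
Up to shifts, the modules $\Ext^q_S(S^{(j)},Q)$ are the Koszul homology of $Q$ with respect to $x_j,y_j$. Computing the left side from a finite free resolution of $G$ over $S^{(j)}$ bounds the dimension of $\Ext^*_S(G,Q)_b$ in the required form.
\end{pf}

\begin{prop}\label{growth}
For every vector bundle $F$ on $(\PP^1)^r$ there is an integer $\kappa$ such that $\OO\preceq F(b)$ and $F\preceq\OO(b)$ for all $b\geq\kappa\one$.
\end{prop}

\begin{pf}
The second assertion is the dual of the first for $F^*$, so we prove the first. Choose a finitely generated module $\Gamma$ with sheaf $F$ and a finite free resolution $P$ of $\Gamma$. Let $n_t$ be the alternating sum of the multiplicities of $S(-t)$ in the $P_i$. Fix an integer $c\geq c_0+2$ such that $-c\one\leq t\leq c\one$ for all $t$ occurring in $P$. We shall choose $\kappa>c$ at the end.

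Fix $b\geq\kappa\one$, and let $R$ be the box $0\leq v\leq b+c\one$. Put
$$h(v)=\dim H(\OO(a+v))=\prod_j|a_j+v_j+1|,\qquad h_F=\dim H(F(a+b)).$$
Take $\langle a\rangle$ so large that, for $v\in R$, the vector $a+v$ has the signs of $a$ and $\langle a+v\rangle\geq2$. Suppose also that $h$ varies by at most a factor 2 on $R$, that $F(a+b)$ has cohomology only in degree $\nu(a)$, and that $h_F\geq h(b)/2$. On $R$, the function $h$ is affine in each variable separately.

Let ${\cal H}$ be the tensor product over $j$ of the modules $\bigoplus_lH^0(\PP^1,\OO(l))$ if $a_j>0$ and $\bigoplus_lH^1(\PP^1,\OO(l))$ if $a_j<0$, shifted by $a$. It is a graded $S$-module with ${\cal H}_v=H(\OO(a+v))$ for $v\in R$. Given $U\subset{\cal H}_0$, put
$$M=SU,\qquad Q={\cal H}/M,\qquad m(v)=\dim M_v,\qquad\theta(v)=m(v)/h(v).$$
We must show that $H^0(F(b))\,U$ has density at least $\theta(0)$. We need three facts about the functions $m$ and $\theta$ on $R$.

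First, $\theta$ is non-decreasing in each variable. For this it suffices, by Lemma \ref{formal}(b), to see that the space spanned by $x$ and $y$ spreads from $V\otimes k[x,y]_l$ to $V\otimes k[x,y]_{l+1}$, for any vector space $V$. Passing to the graded pieces for a complete flag in $V$, we may assume that $V=k$. Comparing initial monomials then shows that a nonzero subspace of dimension $u\leq l+1$ generates one of dimension at least $u+1\geq u(l+2)/(l+1)$.

Second, let $v\in R$ with $v_j\geq2$. The Koszul complex
$$0\to{\cal H}_{v-2\ee_j}\to{\cal H}_{v-\ee_j}^2\to{\cal H}_v\to0$$
is exact. The corresponding complex for $M$ is exact on the left because $M\subset{\cal H}$, and on the right because $M$ is generated in degree 0. Hence
\begin{equation}\label{second}
\dim H_*(x_j,y_j;Q)_v=2m(v-\ee_j)-m(v)-m(v-2\ee_j).
\end{equation}
In particular $m$ is concave in each variable.

Third, put $\gamma=\theta(b+c\one)-\theta(0)$. We claim that if $v$ and $v+\ee_j$ lie in $R$, then
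\begin{equation}\label{increment}
v_j\,\bigl(\theta(v+\ee_j)-\theta(v)\bigr)\leq4\gamma.
\end{equation}
Write $m_l$, $h_l$, $\theta_l$ for the values at the vector obtained from $v$ by making its $j^{\rm th}$ coordinate $l$, and set
$$\phi_l=m_{l+1}h_l-m_lh_{l+1}=h_lh_{l+1}(\theta_{l+1}-\theta_l).$$
Since $h_l$ is affine in $l$, we have $\phi_l-\phi_{l-1}=h_l(m_{l+1}-2m_l+m_{l-1})\leq0$. Thus $\theta_{l+1}-\theta_l\leq4(\theta_{i+1}-\theta_i)$ for $0\leq i<l$. Summing over $i$, with $l=v_j$, gives (\ref{increment}).

Now let $\epsilon=\theta(b+c\one)-\theta(b-c\one)$. This is a sum of $2cr$ increments, each taken at a point whose coordinates are at least $\kappa-c$. So (\ref{increment}) gives
\begin{equation}\label{eps}
\epsilon\leq8cr\gamma/(\kappa-c).
\end{equation}
Between $b-c\one$ and $b+c\one$, the function $m-\theta(b-c\one)h$ takes values in $[0,2h(b)\epsilon]$, and it has the same second differences in each variable as $m$. By (\ref{second}) and Lemma \ref{tor},
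$$\sum_{i>0}\dim\Tor_i(\Gamma,Q)_b\leq4C_0h(b)\epsilon.$$

All terms of the sheafified resolution $\tilde P(a+b)$ have cohomology only in degree $\nu(a)$. Therefore $(P\otimes{\cal H})_b$ is a resolution of $H(F(a+b))$, and $\sum n_th(b-t)=h_F$. The image of $(P_0\otimes M)_b$ in $H(F(a+b))$ is contained in $H^0(F(b))\,U$, and its codimension is
\begin{eqnarray*}
\dim(\Gamma\otimes Q)_b&\leq&\sum_tn_th(b-t)\bigl(1-\theta(b-t)\bigr)+\sum_{i>0}\dim\Tor_i(\Gamma,Q)_b\\
&\leq&h_F\bigl(1-\theta(b)\bigr)+\Bigl(2\sum_t|n_t|+4C_0\Bigr)h(b)\epsilon.
\end{eqnarray*}
Put $C_1=4\sum|n_t|+8C_0$. Then the density of $H^0(F(b))\,U$ is at least
$$\theta(b)-C_1\epsilon\ \geq\ \theta(0)+\gamma-(C_1+1)\epsilon.$$
By (\ref{eps}) this is at least $\theta(0)$ provided that $\kappa\geq c+8cr(C_1+1)$. This bound depends only on $\Gamma$.
\end{pf}

\begin{note}
The error in this proof is measured against $\gamma$, the amount by which $U$ itself grows, and not against the sizes of the $a_j$. This is why the ratios of the $a_j$ play no role.
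\end{note}

\section{A cover fibered by integral curves}\label{cover}

From now on we assume that $n\geq2$. Let $T=(\PP^1)^n$, and let $T_i$ be the product of the factors other than the $i^{\rm th}$. We call the fibers of $T\to T_i$ the coordinate lines. Given a finite morphism $\tau:T\to\PP^n$, put
$$Y=X\times_{\PP^n}T.$$
Both projections $f:Y\to X$ and $\rho:Y\to T$ are finite and flat. We write $\OO_Y(a)=\rho^*\OO_T(a)$, and $\pr_i:Y\to T_i$ for the induced flat families of curves.

\begin{prop}\label{integral}
There is a finite morphism $\tau$ with $\tau^*\OO(1)=\OO_T(n\one)$ such that every fiber of every $\pr_i$ is an integral curve.
\end{prop}

\begin{pf}
Let ${\cal A}=\pi_*\OO_X$, a locally free sheaf of algebras, and let $V=H^0(\PP^1,\OO(n))^{n+1}$. A nonzero $\sigma\in V$ defines a $k(t)$-point of $\PP^n$. Call $\sigma$ good if the pullback of ${\cal A}$ to this point is a field. Let $V^\circ\subset V$ be the set of tuples without common zero. A tuple $\sigma\in V^\circ$ defines a morphism $\PP^1\to\PP^n$, and since $\pi$ is flat, $\sigma$ is good exactly when the curve $X\times_{\PP^n}\PP^1$ is integral. The set $Z$ of tuples in $V^\circ$ that are not good is stable under scalars, and it is closed in $V^\circ$ by [Gr66, 12.2.4].

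We claim that no nonzero point $\sigma$ of the closure $\bar Z\subset V$ is good. Choose a map from a smooth curve $B$ to $\bar Z$ that sends a point $o$ to $\sigma$ and the other points into $Z$. After replacing $B$ by a finite cover, the pullback of ${\cal A}$ to $k(B)(t)$ has zero divisors. Let $\Lambda$ be the local ring of $B\times\PP^1$ at the generic point of $\{o\}\times\PP^1$. It is a discrete valuation ring with residue field $k(t)$. Since $\sigma\neq0$, our family of tuples defines a $\Lambda$-point of $\PP^n$. The pullback of ${\cal A}$ to it is free over $\Lambda$ and contains nonzero elements $x,y$ with $xy=0$. We may assume that neither is divisible by the uniformizer. Their residues are then zero divisors, and the claim follows.

The preimage in $X$ of a general line is irreducible by Bertini's theorem [Jo83], and it is generically reduced because $\pi$ is generically \'etale. Parametrize such a line by a tuple $\lambda$ of linear forms. The tuples $w\lambda$, with $w$ a binary form of degree $n-1$, make up an $n$-dimensional subspace of $V$ all of whose nonzero points are good. This subspace meets the cone $\bar Z$ only at the origin, so $\bar Z$ has codimension at least $n$ in $V$.

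The restriction map from $H^0(T,\OO(n\one))^{n+1}$ to any coordinate line is onto $V$, and the coordinate lines form $n$ families of dimension $n-1$. Hence a general tuple restricts to a point outside $\bar Z$ on every coordinate line. A general tuple also has no common zero on $T$. It therefore defines a morphism $\tau$, which is finite because $\OO_T(n\one)$ is ample.
\end{pf}

We fix such a $\tau$. If $C$ is a fiber of $\pr_i$, we write $\OO_C(m)$ for the restriction of $\OO_Y(m\ee_i)$. Its Euler characteristic is $n\deg{\cal A}+e(m+1)$. So all fibers of all the $\pr_i$ have the same arithmetic genus $g$, and $\chi(\OO_C(m))=em+1-g$.

We next construct a bundle which has few sections on each of these curves.

\begin{prop}\label{A}
There are a vector bundle $A$ on $Y$ and an integer $\alpha>0$ such that, for every $i$:
\begin{enumerate}
\item[(a)] $R^1\pr_{i*}A=0$, and $\pr_{i*}A$ is a vector bundle of rank $\alpha$;
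\item[(b)] the natural map $\pr_i^*\pr_{i*}A\to A$ is the inclusion of a subbundle.
\end{enumerate}
\end{prop}

\begin{pf}
By cohomology and base change, it suffices to arrange that on every fiber $C$ we have $H^1(A|_C)=0$ and $h^0(A|_C)=\alpha$, and that no nonzero section of $A|_C$ vanishes at a point.

Choose $m_0\geq1$ with $H^1(\OO_C(m_0-1))=0$ for all fibers $C$, and put $h_0=em_0+1-g$. Choose $d$ so large that $ed>gh_0$ and that the map
$$H^0(Y,\OO_Y(d\one))\to H^0(\OO_C(d))$$
is onto for all $C$. This is possible by Serre vanishing, applied to the Koszul resolution of a coordinate line tensored with $\rho_*\OO_Y$: the terms of that resolution depend only on the direction of the line. For a given $C$ put
$$E=H^0(\OO_C(m_0)),\qquad F=H^0(\OO_C(m_0+d)),\qquad W=H^0(\OO_C(d)).$$
Then $\dim E=h_0$, $\dim F=h_1:=h_0+ed$, and $\dim W\geq ed+1-g$.

The bundle $\rho_*\OO_C(m_0)$ on $\PP^1$ has no summand of negative degree, so $WE=F$. Let $U\subset E$ have dimension $u$ with $0<u<h_0$. Since $C$ is integral, comparing orders of vanishing at a smooth point gives Hopf's inequality $\dim WU\geq u+\dim W-1$. As $ed>gh_0$, we get
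\begin{equation}\label{hopf}
\dim WU\geq u+ed-g>uh_1/h_0.
\end{equation}
In particular $W$ spreads. Choose positive integers $p,q$ with
$$\frac{h_1}{h_0}<\frac pq<\frac{u+ed-g}{u}\qquad\mbox{for all }0<u<h_0.$$
We shall take for $A$ the kernel of a general map
$$\varphi:\OO_Y(m_0\one)^p\to\OO_Y((m_0+d)\one)^q.$$
The restriction $\varphi_C:E^p\to F^q$ of $\varphi$ can be any matrix with entries in $W$. Fix $i$ and a point $y\in Y$, and let $C$ be the fiber of $\pr_i$ through $y$. We estimate the codimension of three sets of maps $\varphi$.

The maps that are not surjective at $y$ have codimension $p-q+1$.

Next consider the maps for which $\varphi_C$ kills a nonzero tuple $x\in E^p$ vanishing at $y$. The entries of $x$ span a subspace $U$ of some dimension $u$, and $0<u<h_0$ because $\OO_C(m_0)$ is globally generated. The equation $\varphi_Cx=0$ imposes $q\dim WU$ linear conditions on $\varphi$. The tuples with a given value of $u$ depend on at most $pu+h_0^2$ parameters. By (\ref{hopf}), these maps have codimension at least
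$$\min_u\bigl(q(u+ed-g)-pu\bigr)-h_0^2.$$

Finally consider the maps for which $\varphi_C$ is not onto, so that $\eta\varphi_C=0$ for some nonzero $\eta\in(F^*)^q$. If the entries of $\eta$ span $V\subset F^*$, this imposes $p\dim W^tV$ conditions, and $\dim W^tV\geq(h_0/h_1)\dim V$ by Lemma \ref{formal}(b). The tuples with a given value of $\dim V$ depend on at most $q\dim V+h_1^2$ parameters. So the codimension is at least $ph_0/h_1-q-h_1^2$.

After multiplying $p$ and $q$ by a large integer, all three codimensions exceed $n=\dim Y$. The three conditions are closed in the pair $(\varphi,y)$, so a general $\varphi$ satisfies none of them, for any $i$ and $y$. Its kernel $A$ is a vector bundle with $H^0(A|_C)=\ker\varphi_C$ and $H^1(A|_C)={\rm coker}\,\varphi_C=0$. It has the required properties, with $\alpha=ph_0-qh_1$.
\end{pf}

\section{Supernatural bundles as kernels}\label{kernels}

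Property (b) of $A$ lets us lift arbitrary maps from $T_i$ to $Y$, so that the results of section \ref{spread} can be applied to maps on $Y$.

\begin{lem}\label{B}
For $\mu$ sufficiently large, the line bundles $B_l=\OO_Y(\mu\one+\ee_l)$, $1\leq l\leq n$, have the following properties for all $i$ and $l$:
\begin{enumerate}
\item[(a)] $R^1\pr_{i*}B_l=0$, and $\pr_{i*}B_l$ is a vector bundle of rank $\beta+e\delta_{il}$, where $\beta=e\mu+1-g>\alpha$;
\item[(b)] $A^*\otimes B_l$ is globally generated;
\item[(c)] the map $\Hom_Y(A,B_l)\to\Hom_{T_i}(\pr_{i*}A,\pr_{i*}B_l)$ is onto;
\item[(d)] $\pr_{i*}A\preceq\pr_{i*}B_l$.
\end{enumerate}
\end{lem}

\begin{pf}
Parts (a) and (b) are immediate. By adjunction, the map in (c) is restriction to the subbundle $\pr_i^*\pr_{i*}A\subset A$. If $A_i$ is the quotient bundle, the cokernel of this map embeds in $H^1(Y,A_i^*\otimes B_l)$, which vanishes for large $\mu$.

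For (d), let $N_m=\pr_{i*}\OO_Y(m\ee_i)$, and let $G$ be the restriction of $\rho_*\OO_Y$ to the copy of $T_i$ in $T$ on which the $i^{\rm th}$ coordinate is $\infty$. For $m\geq m_0$, with $m_0$ as in the proof of Proposition \ref{A}, there are exact sequences of vector bundles on $T_i$
$$0\to N_m\to N_{m+1}\to G\to0.$$
Choose $\kappa$ so that Proposition \ref{growth} holds for $\pr_{i*}A$, $N_{m_0}$ and $G$, and so that $H^1(N_{m_0}(b))=H^1(G(b))=0$ for $b\geq\kappa\one$. For such $b$, induction on $m$ gives $H^1(N_m(b))=0$, so that $H^0(N_{m+1}(b))\to H^0(G(b))$ is onto. By Lemmas \ref{pure} and \ref{formal}(c), a second induction gives
$$\OO\preceq N_m(b)\qquad\mbox{for all }m\geq m_0,\ b\geq\kappa\one.$$
Here $\kappa$ does not depend on $m$. If $\mu\geq\max(m_0,2\kappa)$, then $\pr_{i*}B_l=N_m(b+\kappa\one)$ for some such $m$ and $b$. Hence $\pr_{i*}A\preceq\OO(\kappa\one)\preceq\pr_{i*}B_l$.
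\end{pf}

\begin{pf}[Proof of Theorem \ref{main}]
It suffices to find a vector bundle $E\neq0$ on $X$ such that $E(z_i)$ has no cohomology for $i=1,\ldots,n$. Indeed, apply Theorem \ref{ES} to $\pi_*E$. Each supernatural table in the decomposition vanishes at all the $z_i$, so it has root sequence $z$, and therefore $E$ is supernatural. If $n=1$ we take $E=L(-z_1)$, where $L$ is a general line bundle with $\chi(L)=0$.

Let $n\geq2$, and fix $Y$, $A$ and the $B_l$ as above. These do not depend on $z$. Given an $s$-separated sequence $z\in\ZZ^n$, put
$$a^{(i)}=n(z_i\one-z).$$
The $i^{\rm th}$ coordinate of $a^{(i)}$ is 0, and the others have absolute value at least $s$. Thus $\OO_Y(a^{(i)})$ is pulled back from $T_i$. The cohomology of $A(a^{(i)})$ and of $B_l(a^{(i)})$ is then that of the corresponding twists of $\pr_{i*}A$ and $\pr_{i*}B_l$. For large $s$ it is concentrated in degree $i-1$, by Lemma \ref{pure}. Put
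$$E_i=H^{i-1}(Y,A(a^{(i)})),\qquad F_{il}=H^{i-1}(Y,B_l(a^{(i)})).$$
By parts (c) and (d) of Lemma \ref{B}, for large $s$ the image of $\Hom_Y(A,B_l)$ in $\Hom(E_i,F_{il})$ spreads.

Consider the linear equations
\begin{equation}\label{balance}
\sum_{l=1}^n\frac{\dim F_{il}}{\dim E_i}\,x_l=1,\qquad i=1,\ldots,n.
\end{equation}
By Lemma \ref{pure}, as $s\to\infty$ their matrix tends to $\bigl((\beta+e\delta_{il})/\alpha\bigr)$, uniformly in $z$. The limit matrix is invertible, and the limit system has the solution $x_l=\alpha/(n\beta+e)$, which is positive and has sum less than 1. So for large $s$ the system (\ref{balance}) has a positive rational solution with sum less than 1. We now fix $s$ large enough for this and for the assertions of the preceding paragraph.

Write the solution as $x_l=q_l/p$. Then $p>\sum q_l$, and $p\dim E_i=\sum_lq_l\dim F_{il}$ for every $i$. For a sufficiently divisible $m\geq n$, consider the vector space of maps
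$$\Phi:A^{mp}\to\bigoplus_lB_l^{mq_l}.$$
For each $i$, the maps that induce an isomorphism $E_i^{mp}\to\bigoplus_lF_{il}^{mq_l}$ form an open set, which is nonempty by Lemma \ref{hall}. The rank of the source exceeds that of the target by at least $n$, so by Lemma \ref{B}(b) a general $\Phi$ is also surjective. The kernel $K$ of a general $\Phi$ is therefore a nonzero vector bundle on $Y$, and $K(a^{(i)})$ has no cohomology for every $i$.

Put $E=f_*(K(-nz))$. It is a vector bundle on $X$ because $f$ is finite and flat. Since $f^*\OO_X(1)=\OO_Y(n\one)$, we have $H^*(X,E(z_i))=H^*(Y,K(a^{(i)}))=0$.
\end{pf}

\section{Consequences of the main theorem}\label{comments}

\begin{pf}[Proof of Corollary \ref{cone}]
We know that $C(X)\subset C(\PP^n)$. Suppose that $\gamma\in C(\PP^n)$, and decompose it as in Theorem \ref{ES}. Let $z$ be one of the root sequences that occur. We claim that $u_i\leq z_i\leq v_i$ for all $i$.

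Suppose that $z_i>v_i$, and let $t=z_i-l-1$ be the largest integer below $z_i$ that is not a root. Then $\gamma_{i+l,t}\neq0$. But $t\geq v_i-l\geq v_{i+l}$, contrary to the hypothesis. The inequality $z_i\geq u_i$ is proved in the same way, using the least non-root above $z_i$. Thus $z$ is $s$-separated, and its table lies in $C(X)$ by Theorem \ref{main}.
\end{pf}

\begin{pf}[Proof of Corollary \ref{natural}]
Put $u_i=\lfloor\xi_i\rfloor$. The $2^n$ sequences $z$ with $z_i\in\{u_i,u_i+1\}$ are all $s$-separated, so each is the root sequence of a supernatural bundle $E_z$ on $X$. Each factor $t-\xi_i$ is a convex combination of $t-u_i$ and $t-u_i-1$. Hence $P$ is a non-negative real combination of the polynomials $\prod(t-z_i)$. Since all these polynomials are rational, the coefficients may be chosen rational. A suitable direct sum $E$ of copies of the $E_z$ then has as its Hilbert polynomial a positive multiple of $P$.

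If $H^i(E(t))\neq0$, then $u_{i+1}<t\leq u_i$, where $u_0=\infty$ and $u_{n+1}=-\infty$. These ranges are disjoint, so $E$ has natural cohomology.
\end{pf}

\begin{ex}
Let $X$ be any smooth projective threefold. For every integer $D\geq(s+1)^2$ there is a vector bundle on $X$ with natural cohomology whose Hilbert polynomial is proportional to $t^3-Dt$. For every $D\geq s$ there is a supernatural bundle with roots $s,0,-D$.
\end{ex}

The equally spaced sequence $-d,-2d,\ldots,-nd$, with $d\geq s$, corresponds to an Ulrich bundle for $\OO_X(d)$. The surfaces of [AnCh26] show that the hypothesis of separation cannot be dropped, even for such sequences.

Finally, the theorem also supplies the shorter root sequences that occur in the cohomology tables of coherent sheaves. A general linear section of $X$ of dimension $m\geq1$ is again integral and locally Cohen--Macaulay. We may apply Theorem \ref{main} to one such section in each dimension and take the largest of the resulting constants $s$. Then every $s$-separated sequence $z_1>\cdots>z_m$ with $1\leq m\leq n$ is the root sequence of a supernatural sheaf of dimension $m$ on $X$.

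\begin{thebibliography}{IyMaWa23}

\bibitem[AlKi07]{AlKi07} L. \'Alvarez-C\'onsul and A. King: A functorial construction of moduli of sheaves, {\em Invent. Math.} {\bf 168} (2007), 613--666.

\bibitem[AnCh26]{AnCh26} C. Anghel and F. Chindea: Geometric obstructions to lim Cohen--Macaulay sequences, preprint, arXiv:2611.41725.

\bibitem[CoHu20]{CoHu20} I. Coskun and J. Huizenga: Brill--Noether problems, Ulrich bundles and the cohomology of moduli spaces of sheaves, {\em Mat. Contemp.} {\bf 47} (2020), 21--72.

\bibitem[Co95]{Co95} D. Cox: The homogeneous coordinate ring of a toric variety, {\em J. Alg. Geom.} {\bf 4} (1995), 17--50.

\bibitem[DeWe00]{DeWe00} H. Derksen and J. Weyman: Semi-invariants of quivers and saturation for Littlewood--Richardson coefficients, {\em J. Am. Math. Soc.} {\bf 13} (2000), 467--479.

\bibitem[EiSc03]{EiSc03} D. Eisenbud and F.-O. Schreyer, with an appendix by J. Weyman: Resultants and Chow forms via exterior syzygies, {\em J. Am. Math. Soc.} {\bf 16} (2003), 537--579.

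\bibitem[EiSc09]{EiSc09} D. Eisenbud and F.-O. Schreyer: Betti numbers of graded modules and cohomology of vector bundles, {\em J. Am. Math. Soc.} {\bf 22} (2009), 859--888.

\bibitem[EiSc11]{EiSc11} D. Eisenbud and F.-O. Schreyer: Boij--S\"oderberg theory, pp.\ 35--48 in {\em Combinatorial Aspects of Commutative Algebra and Algebraic Geometry}, Abel Symp. {\bf 6}, Springer, 2011.

\bibitem[Fa93]{Fa93} G. Faltings: Stable $G$-bundles and projective connections, {\em J. Alg. Geom.} {\bf 2} (1993), 507--568.

\bibitem[FoRe04]{FoRe04} M. Fortin and C. Reutenauer: Commutative/noncommutative rank of linear matrices and subspaces of matrices of low rank, {\em S\'em. Lothar. Combin.} {\bf 52} (2004), Art.\ B52f.

\bibitem[Gr66]{Gr66} A. Grothendieck: \'El\'ements de g\'eom\'etrie alg\'ebrique IV, troisi\`eme partie, {\em Publ. Math. IH\'ES} {\bf 28} (1966).

\bibitem[HaHi82]{HaHi82} R. Hartshorne and A. Hirschowitz: Cohomology of a general instanton bundle, {\em Ann. Sci. \'Ec. Norm. Sup.} {\bf 15} (1982), 365--390.

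\bibitem[IyMaWa23]{IyMaWa23} S. Iyengar, L. Ma, and M. Walker: Lim Ulrich sequences and Boij--S\"oderberg cones of sheaves on projective varieties, {\em Forum Math. Sigma} {\bf 11} (2023).

\bibitem[Jo83]{Jo83} J.-P. Jouanolou: {\em Th\'eor\`emes de Bertini et applications}, Progress in Math. {\bf 42}, Birkh\"auser, 1983.

\bibitem[Ki94]{Ki94} A. King: Moduli of representations of finite-dimensional algebras, {\em Quart. J. Math. Oxford} {\bf 45} (1994), 515--530.

\end{thebibliography}
\end{document}
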